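\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\sn}{\sigma_N}
\newcommand{\hp}{\widehat\psi}
\newcommand{\PP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ch}{\operatorname{ch}}
\allowdisplaybreaks

\title[Strong Szeg\H{o} and Fisher--Hartwig theorems]{The strong Szeg\H{o} and Fisher--Hartwig theorems on the multi-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Toeplitz determinants $\det T_{\sn}\varphi$ with a nonnegative symbol $\varphi$ on $\T^d$, where $\sn=N\Omega\cap\Z^d$ and $\Omega$ is any convex body. The main result is a Fisher--Hartwig formula in every dimension. If $\varphi$ has power singularities and jumps along a smooth hypersurface, then
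$$
\log\det T_{\sn}\varphi=|\sn|\int_{\T^d}\log\varphi\,dm+AN^{d-1}\log N+BN^{d-1}+o(N^{d-1}),
$$
with explicit constants $A$ and $B$, the latter involving the Barnes $G$-function. We also prove the strong Szeg\H{o} theorem for $A_\infty$ weights under the optimal condition $\log\varphi\in H^{1/2}$, and show that this condition alone is insufficient when $d\ge2$. As an application, we find the term of order $N^{d-1}$ in the entanglement entropy of free lattice fermions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi\ge0$ be a function on $\T=\R/2\pi\Z$ such that $\varphi$ and $\psi=\log\varphi$ are integrable, and put $D_n(\varphi)=\det\{\widehat\varphi(i-j)\}_{i,j=1}^n$. By the first Szeg\H{o} limit theorem, $\log D_n(\varphi)=n\hp(0)+o(n)$. Two classical results describe the remainder. The first is the strong Szeg\H{o} theorem in the form due to Ibragimov \cite{Ib} (see \cite[Chapter 6]{Si}).

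\begin{thm}\label{ibr}
Whether or not the series converges,
$$
\lim_{n\to\infty}\big(\log D_n(\varphi)-n\hp(0)\big)=\sum_{k\ge1}k|\hp(k)|^2 .
$$
\end{thm}

\noindent The series diverges if $\varphi$ has a jump or a power singularity. The asymptotics are then given by the formula of Fisher and Hartwig \cite{FH}, established in \cite{W73,Ba,BS,DIK} among other works. Its basic case is an identity.

\begin{thm}[\cite{BS}]\label{pure}
Let $\zeta=\alpha+i\kappa$ with $\alpha>-1/2$ and $\kappa\in\R$, and let
$u_\zeta(\theta)=2\alpha\log\big(2\sin\frac\theta2\big)+\kappa(\pi-\theta)$ for $0<\theta<2\pi$. Then
$$
D_n(e^{u_\zeta})=\prod_{j=1}^n\frac{\Gamma(j)\Gamma(j+2\alpha)}{|\Gamma(j+\zeta)|^2}.
$$
Hence, locally uniformly in $\zeta$,
$$
\log D_n(e^{u_\zeta})=|\zeta|^2\log n+\mathcal G(\zeta)+O(1/n),\qquad
\mathcal G(\zeta)=\log\frac{|G(1+\zeta)|^2}{G(1+2\alpha)},
$$
where $G$ is the Barnes function.
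\end{thm}

We now pass to $\T^d$, $1\le d<\infty$, with normalized Haar measure $m$. For a finite set $\sigma\subset\Z^d$, write $T_\sigma\varphi=\{\widehat\varphi(x-y)\}_{x,y\in\sigma}$ and
\begin{align*}
H_\sigma(\psi)&=\log\det T_\sigma e^\psi-|\sigma|\int\psi\,dm,\\
V_\sigma(\psi)&=\frac12\sum_{k\in\Z^d}|\sigma\setminus(\sigma+k)|\,|\hp(k)|^2 .
\end{align*}
Thus $V_\sigma$ is the quadratic term of $H_\sigma$ at $\psi=0$. Answering a question of Nikolski and Pushnitski \cite{NP}, Guo, Li and Zhou \cite{GLZ} proved that $H_\sigma(\psi)\ge0$ and that $H_\sigma(\psi)=o(|\sigma|)$ along every F{\o}lner sequence. Our aim is to find the true size of $H_\sigma$, that is, the counterparts of Theorems \ref{ibr} and \ref{pure}.

Throughout, $\Omega\subset\R^d$ is a compact convex set with nonempty interior, and $\sn=N\Omega\cap\Z^d$ for real $N\to\infty$. For example, the simplex $\{y\ge0:\sum y_j\log p_j\le1\}$ with $N=\log X$ gives the multiplicative Toeplitz matrices of \cite{GLZ} indexed by the integers up to $X$ composed of the primes $p_1,\dots,p_d$. With $n$ the unit normal of $\partial\Omega$, set
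$$
b_\Omega(y)=\frac12\int_{\partial\Omega}|y\cdot n|\,dS,\qquad
E_\Omega(\psi)=\frac12\sum_kb_\Omega(k)|\hp(k)|^2 .
$$
For a unit vector $\nu$, $b_\Omega(\nu)$ is the area of the orthogonal projection $\Omega_\nu$ of $\Omega$ onto $\nu^\perp$. Hence $E_\Omega(\psi)<\infty$ exactly when $\psi\in H^{1/2}$, i.e. $\sum|k||\hp(k)|^2<\infty$.

For regular symbols, the relation $H_{\sn}\sim N^{d-1}E_\Omega$ goes back to Widom \cite{W60}, Linnik \cite{Li} and Doktorskii \cite{Do}. These works concern continuous nonvanishing symbols with absolutely summable Fourier coefficients. We obtain the optimal condition in the Muckenhoupt class $A_\infty$, defined by
$$
[\varphi]=\sup_I\,\langle\varphi\rangle_I\,e^{-\langle\psi\rangle_I}<\infty ,
$$
where $\langle\cdot\rangle_I$ is the average over a cube $I\subset\R^d$.

\begin{thm}\label{strong}
Let $\varphi$ and $\psi=\log\varphi$ be integrable on $\T^d$.
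\begin{enumerate}
\item We always have $\liminf N^{1-d}H_{\sn}(\psi)\ge E_\Omega(\psi)$.
\item If $\varphi\in A_\infty$, then $\lim N^{1-d}H_{\sn}(\psi)=E_\Omega(\psi)\in[0,\infty]$.
\item If $d\ge2$, there is an integrable $\varphi\ge1$ with $\psi\in H^{1/2}$ such that $\limsup N^{1-d}H_{\sn}(\psi)=\infty$ for every $\Omega$.
\end{enumerate}
\end{thm}

\noindent When $d=1$, the condition $\psi\in H^{1/2}$ implies $\varphi\in A_\infty$. So (2) is an extension of Theorem \ref{ibr}, while (3) shows that its literal extension is false.

We turn to singular symbols. Let $\Sigma\subset\T^d$ be a smooth closed hypersurface with unit normal field $\nu$ and signed distance $\rho$. We call $\varphi$ a \emph{Fisher--Hartwig symbol} if it is smooth and positive off $\Sigma$ and, near $\Sigma$,
\begin{equation}\label{fhsym}
\psi=2\alpha\log|\rho|+2\pi\kappa\,\mathbf 1_{\{\rho>0\}}+\psi_0 .
\end{equation}
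Here $\alpha>-1/2$ is constant near each component of $\Sigma$, and $\kappa,\psi_0$ are smooth real functions. Examples are positive symbols with a jump across $\Sigma$, and $|f|^{2\alpha}$ for a smooth real $f$ having $0$ as a regular value. On $\Sigma$ we put $\zeta=\alpha+i\kappa$ and $d\varsigma=(2\pi)^{1-d}dS$.

For pure jumps, in the setting of Wiener--Hopf operators, the term of order $N^{d-1}\log N$ is given by Widom's conjecture \cite{W82}, proved by Sobolev \cite{So}. To our knowledge, neither this term for power singularities nor the term of order $N^{d-1}$ was known for $d\ge2$, apart from cases that separate into one-dimensional problems. The following is our main theorem. Let $\gamma$ be Euler's constant and
$$
\mathcal C(\zeta)=\mathcal G(\zeta)-(1+\gamma)|\zeta|^2 .
$$

\begin{thm}\label{main}
For every Fisher--Hartwig symbol there is $\eta>0$ such that
$$
H_{\sn}(\psi)=V_{\sn}(\psi)+N^{d-1}\int_\Sigma b_\Omega(\nu)\,\mathcal C(\zeta)\,d\varsigma+O(N^{d-1-\eta}).
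$$
\end{thm}

\noindent No smoothness or curvature is required of $\Omega$. Expanding $V_{\sn}$ gives a formula of the classical shape. For $y\in\Omega_\nu$, let $\ch_\nu(y)$ be the length of the chord $\Omega\cap(y+\R\nu)$.

\begin{thm}\label{three}
Let $\varphi$ be a Fisher--Hartwig symbol and $A=\int_\Sigma|\zeta|^2b_\Omega(\nu)\,d\varsigma$. The limit
$$
E^{\rm ren}_\Omega(\psi)=\lim_{N\to\infty}\Big(\frac12\sum_kb_\Omega(k)|\hp(k)|^2e^{-|k|/N}-A\log N\Big)
$$
exists, and
$$
\log\det T_{\sn}\varphi=|\sn|\int\psi\,dm+AN^{d-1}\log N+BN^{d-1}+o(N^{d-1}),
$$
where
$$
B=E^{\rm ren}_\Omega(\psi)+\int_\Sigma\int_{\Omega_\nu}\Big(|\zeta|^2\log\ch_\nu(y)+\mathcal G(\zeta)\Big)\,dy\,d\varsigma .
$$
\end{thm}

\noindent For $d=1$ this is the Fisher--Hartwig formula for positive symbols. In general, each point of $\Sigma$ contributes one copy of Theorem \ref{pure} for every chord of $\Omega$ parallel to its normal. At the logarithmic order this picture is familiar from \cite{W82} and from the heuristics of \cite{Sw}.

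Finally, let $\mathcal F\subset\T^d$ be an open set with smooth boundary $\Sigma$, and put
$$
S_N=\operatorname{Tr}h(T_{\sn}\mathbf 1_{\mathcal F}),\qquad h(x)=-x\log x-(1-x)\log(1-x).
$$
This is the entanglement entropy of the region $\sn$ for free fermions with Fermi sea $\mathcal F$. Its leading term was predicted by Gioev and Klich \cite{GK} and proved in the continuum in \cite{LSS}. For $d=1$ the next term is due to Jin and Korepin \cite{JK}. We obtain it in all dimensions.

\begin{thm}\label{entropy}
Let $a=\int_\Sigma b_\Omega(\nu)\,d\varsigma$. Then
$$
S_N=\frac a6N^{d-1}\log N+B_{\mathcal F}N^{d-1}+o(N^{d-1}),
$$
where
\begin{gather*}
B_{\mathcal F}=\frac{2\pi^2}3E^{\rm ren}_\Omega(\mathbf 1_{\mathcal F})+\frac16\int_\Sigma\int_{\Omega_\nu}\log\ch_\nu(y)\,dy\,d\varsigma+a\Upsilon,\\
\Upsilon=\int_\R\frac{\mathcal G(it/2\pi)}{4\sinh^2(t/2)}\,dt .
\end{gather*}
\end{thm}

The proofs take Theorems \ref{ibr} and \ref{pure} as input, and they use the positivity of $\varphi$ and the convexity of $\Omega$ throughout. We write $H_\sigma$ as a sum of nonnegative terms which decrease as $\sigma$ grows. This reduces symbols that are smooth on a scale $N^{-1+\varepsilon}$ to half-spaces. Finer scales are handled by comparing Christoffel functions. Several tools are classical: the inequality of Helson and Lowdenslager \cite{HL}, the Berezin--Lieb inequality, commutator bounds of Combes--Thomas type, and localization of Christoffel functions as in \cite{MNT}. For a recent one-dimensional study of the terms beyond the quadratic one for rough symbols, see \cite{BD}.

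Section \ref{s2} develops the local decomposition. Theorem \ref{strong} is proved in Section \ref{s3}, and Theorems \ref{main} and \ref{three} in Section \ref{s4}. Section \ref{s5} treats the entropy. The letters $C,c,\eta$ denote positive constants that may change from line to line.

\section{Some preliminary results}\label{s2}

For any $\sigma\subset\Z^d$, let $\PP_\sigma$ be the space of trigonometric polynomials with spectrum in $\sigma$. Put $B_a=\{x\in\Z^d:|x|\le a\}$. We assume $\varphi,\psi\in L^1$, and also $\psi\in L^2$ whenever $V_\sigma$ occurs.

\begin{lem}\label{mono}
Let $\sigma$ be the set of lattice points of a bounded convex set, and let $\sigma'\supset\sigma$ be finite. Then $H_\sigma\le H_{\sigma'}$ and $V_\sigma\le V_{\sigma'}$.
\end{lem}

\begin{proof}
If $\sigma'\ne\sigma$, the convex hull of $\sigma'$ has a vertex $x\notin\sigma$. Choose $q\in\Z^d$ with $q\cdot(y-x)>0$ for all $y\in\sigma'\setminus\{x\}$. Then
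$$
\frac{\det T_{\sigma'}\varphi}{\det T_{\sigma'\setminus\{x\}}\varphi}=\min_p\int|1+p|^2\varphi\,dm,
$$
where $p$ has spectrum in $(\sigma'\setminus\{x\})-x$. For fixed $\xi$, the function $1+p(\xi+\theta q)$ is a polynomial in $e^{i\theta}$ with constant term $1$. Hence $\int\log|1+p|\,dm\ge0$, and by Jensen's inequality the ratio is at least $\exp\int\psi\,dm$. Removing vertices one at a time proves the first claim.

For $k\neq0$, the number $|\sigma'\setminus(\sigma'+k)|$ is at least the number of cosets of $\Z k$ meeting $\sigma'$. For $\sigma$ there is equality, by convexity. This proves the second claim.
\end{proof}

For $x\in\sigma\subset\Z^d$ and $t>0$, define
\begin{align*}
r_\sigma(x,t)&=\sup_{p\in\PP_\sigma}\Big(2\operatorname{Re}\widehat p(x)-\int|p|^2(\varphi+t)\,dm\Big),\\
\ell_\sigma(x)&=\int_0^\infty\big(r_{\Z^d}(x,t)-r_\sigma(x,t)\big)\,dt .
\end{align*}
We have $r_{\Z^d}(x,t)=\int(\varphi+t)^{-1}dm$. For finite $\sigma$, $r_\sigma(x,t)$ is the $(x,x)$ entry of $(T_\sigma\varphi+t)^{-1}$. Since $\log y=\int_0^\infty\big((1+t)^{-1}-(y+t)^{-1}\big)dt$, for finite $\sigma$ we get
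$$
\ell_\sigma(x)=(\log T_\sigma\varphi)_{xx}-\int\psi\,dm,\qquad H_\sigma=\sum_{x\in\sigma}\ell_\sigma(x).
$$
The following properties are immediate from the definition.
\begin{enumerate}
\item[(i)] $\ell_\sigma(x)$ decreases as $\sigma$ grows, and $\ell_{\Z^d}=0$.
\item[(ii)] $\ell_\sigma(x)$ is unchanged if $\sigma$ and $x$ are both translated, or both reflected in the origin.
\item[(iii)] If $\sigma_j\uparrow\sigma$, then $\ell_{\sigma_j}(x)\downarrow\ell_\sigma(x)$.
\end{enumerate}
Put $\lambda(a)=\ell_{B_a}(0)$. Then $\ell_\sigma(x)\le\lambda(a)$ whenever $x+B_a\subset\sigma$.

The function $\ell^V_\sigma(x)=\frac12\sum_{y\notin\sigma}|\hp(y-x)|^2$ also satisfies (i)--(iii), and it sums to $V_\sigma$. \emph{Lemmas \ref{ainf}--\ref{half} and Proposition \ref{geo} below hold equally for $\ell^V$ and $V$.} For the lemmas this follows directly from the formula for $\ell^V$ and Parseval's identity. For the proposition the proof is the same.

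Let $\omega(r)=\sup_{|v|\le r}\|\psi(\cdot+v)-\psi\|_2$.

\begin{lem}\label{ainf}
If $\varphi\in A_\infty$, then $\lambda(0)\le C$ and $\lambda(2R)\le C\omega(1/R)^2$ for $R\ge1$. The constant depends only on $d$ and $[\varphi]$.
\end{lem}

\begin{proof}
Clearly $\lambda(0)\le\log[\varphi]$. Choose $g\in\PP_{B_R}$ with $\|g\|_2=1$ whose coefficients are samples of a fixed smooth bump dilated by $R$. Then $\Phi=|g|^2$ satisfies
\begin{equation}\label{ker}
\Phi(v)\le C_MR^d(1+R|v|)^{-M}\qquad(v\in[-\pi,\pi]^d)
\end{equation}
for every $M$. Let $T=T_{B_R}\varphi$ and $g_\xi=g(\cdot-\xi)$. By Jensen's inequality,
$$
\sum_x|\widehat g(x)|^2(\log T)_{xx}=\int\langle(\log T)g_\xi,g_\xi\rangle\,dm(\xi)\le\int\log\langle Tg_\xi,g_\xi\rangle\,dm(\xi).
$$
Since $\ell_{B_R}(x)\ge\lambda(2R)$ for $x\in B_R$, we obtain
\begin{equation}\label{BL}
\lambda(2R)\le\int\Big(\log\int\varphi(\xi+v)\Phi(v)\,dm(v)-\psi(\xi)\Big)dm(\xi).
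\end{equation}

Next let $f=\psi-c$ for a real constant $c$, let $I$ be a cube, and put $L=\max(1,\langle|f|\rangle_I)$. We claim that
\begin{equation}\label{CZ}
\langle e^f-1-f\rangle_I\le Ce^{2^dL}\langle f^2\rangle_I .
\end{equation}
Take the Calder\'on--Zygmund cubes $I'\subset I$ of $|f|$ at height $L$. Outside them $|f|\le L$, so $e^f-1-f\le e^Lf^2$. On each of them $\langle e^f\rangle_{I'}\le[\varphi]e^{2^dL}$, $\langle|f|\rangle_{I'}\le2^dL$ and $\langle f^2\rangle_{I'}\ge1$. This gives \eqref{CZ}.

Fix $\xi$, take $c=c(\xi)=\int\psi(\xi+v)\Phi(v)\,dm(v)$, and let $I_j$ be the cube with centre $\xi$ and side $2^j/R$. The $A_\infty$ condition gives $\|\psi\|_{BMO}\le2[\varphi]$, so $\langle|f|\rangle_{I_j}\le C(j+1)$. By \eqref{ker} with $M$ large and \eqref{CZ},
\begin{align*}
\log\int\varphi(\xi+v)\Phi(v)\,dm(v)-c(\xi)&\le\int(e^f-1-f)(\xi+v)\Phi(v)\,dm(v)\\
&\le C\sum_{j\ge0}8^{-j}\langle f^2\rangle_{I_j}.
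\end{align*}
Since $\omega(tr)\le(1+t)\omega(r)$, the integral of $\langle f^2\rangle_{I_j}$ in $\xi$ is at most $C4^j\omega(1/R)^2$. Also $\int c\,dm=\int\psi\,dm$. Now use \eqref{BL}.
\end{proof}

\begin{lem}\label{local}
Suppose that $|\partial^\beta\psi|\le C_\beta L^{|\beta|}$ for all $\beta\ne0$. Then, for all $x\in\sigma\subset\Z^d$, $R\ge1$ and $M\ge1$,
$$
0\le\ell_{\sigma\cap(x+B_R)}(x)-\ell_\sigma(x)\le C_M\frac{\max\varphi}{\min\varphi}\Big(\frac LR\Big)^{2M}.
$$
\end{lem}

\begin{proof}
We may assume that $x=0$ and that $\sigma$ is finite. Put $m_0=\min\varphi$, $m_1=\max\varphi$, $\vartheta=m_1/(m_1+t)$ and $T=T_\sigma\varphi+t$. Let $X$ be multiplication by the $i$th coordinate on $\ell^2(\sigma)$. Then $\operatorname{ad}_X^jT=T_\sigma\big((-\sqrt{-1}\,\partial_i)^j\varphi\big)$ for $j\geq1$, and $|\partial_i^j\varphi|\le C_jL^j\vartheta(\varphi+t)$. Hence
$$
\|T^{-1/2}(\operatorname{ad}_X^jT)T^{-1/2}\|\le C_jL^j\vartheta .
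$$
By the Leibniz rule,
$$
\|X^MT^{-1}e_0\|=\|(\operatorname{ad}_X^MT^{-1})e_0\|\le C_ML^M\vartheta/(m_0+t).
$$
The maximizer in the definition of $r_\sigma(0,t)$ has coefficient vector $T^{-1}e_0$. Using its truncation to $B_R$ as a test function gives
$$
r_\sigma(0,t)-r_{\sigma\cap B_R}(0,t)\le C_M\frac{(m_1+t)\vartheta^2}{(m_0+t)^2}\Big(\frac LR\Big)^{2M}.
$$
The integral of the first fraction over $t>0$ is at most $m_1/m_0$.
\end{proof}

For a primitive vector $q\in\Z^d$, let $\Pi_q=\{x\in\Z^d:q\cdot x\ge0\}$. Choose points $x_j\in\Z^d$ with $q\cdot x_j=j$. By (ii), the choice will not matter.

\begin{lem}\label{half}
If $\int_0^\infty\lambda(a)\,da<\infty$, then
$$
\sum_{j\ge0}\ell_{\Pi_q}(x_j)=\frac14\sum_k|q\cdot k||\hp(k)|^2<\infty .
$$
\end{lem}

\begin{proof}
Let $Y_M=\{x:0\le q\cdot x<M\}$. Then $\ell_{Y_M}(x_j)=\ell_{Y_M}(x_{M-1-j})$, and this is at most $\lambda(j/|q|)$ for $j\le(M-1)/2$. By (iii) and dominated convergence,
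\begin{equation}\label{slab}
\sum_{j<M}\ell_{Y_M}(x_j)\longrightarrow2\sum_{j\ge0}\ell_{\Pi_q}(x_j)<\infty .
\end{equation}

After a change of variables in $GL_d(\Z)$, we may assume $q=e_1$ and $x_j=je_1$. Write $\xi=(\xi_1,\xi')$. An element of $\PP_{Y_M}$ has the form $\sum_{j<M}c_j(\xi')e^{ij\xi_1}$. Maximize over the vector $c(\xi')$ separately for each $\xi'$. The maximizer is measurable with norm at most $1/t$, so it is a bounded a.e.\ limit of trigonometric polynomials. Therefore $r_{Y_M}(x_j,t)$ is the average over $\xi'$ of the corresponding one-dimensional quantity. It follows that
$$
\sum_{j<M}\ell_{Y_M}(x_j)=\int H_{\{0,\dots,M-1\}}\big(\psi(\cdot,\xi')\big)\,dm(\xi').
$$
The integrand increases with $M$ by Lemma \ref{mono}. By Theorem \ref{ibr} and Parseval's identity, the integral tends to $\frac12\sum_k|k_1||\hp(k)|^2$. Compare with \eqref{slab}.
\end{proof}

Define
$$
\Theta_Q(R)=\max_{q\text{ primitive},\ |q|\le Q}\ \sum_{0\le j\le R|q|}\Big(\ell_{\Pi_q\cap(x_j+B_R)}(x_j)-\ell_{\Pi_q}(x_j)\Big).
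$$

\begin{prop}\label{geo}
Suppose that $\Lambda_0=\lambda(0)+\int_0^\infty\lambda(a)\,da<\infty$. There is $C=C(\Omega)$ such that, for $Q\ge C$ and $1\le R\le N/C$,
$$
|N^{1-d}H_{\sn}-E_\Omega|\le\frac{CE_\Omega}Q+CQ^C\Big(\int_{R-1}^\infty\lambda(a)\,da+\Theta_Q(R)+\frac RN\Lambda_0\Big).
$$
In particular, $N^{1-d}H_{\sn}\to E_\Omega<\infty$.
\end{prop}

\begin{proof}
Let $P^+$ be the intersection of the supporting half-spaces of $\Omega$ with primitive normals of length at most $Q$. Every unit vector is within $C/Q$ of one of these directions, so $P^+$ lies in the $C/Q$-neighbourhood of $\Omega$. Shrinking $P^+$ about an interior point of $\Omega$ by a factor $1-C/Q$ gives a polytope $P^-\subset\Omega$. Projection areas are monotone and homogeneous, so $E_{P^\pm}=(1+O(1/Q))E_\Omega$. By Lemma \ref{mono}, it suffices to treat $P=P^\pm$.

Write $P=\{y:q_i\cdot y\ge c_i\text{ for all }i\}$, with $O(Q^d)$ distinct primitive vectors $q_i$ and corresponding faces $F_i$. Put $a_i(x)=(q_i\cdot x-\lceil Nc_i\rceil)/|q_i|$. Then $\sigma=NP\cap\Z^d$ is defined by the inequalities $a_i\ge0$, and
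\begin{equation}\label{depth}
\ell_\sigma(x)\le\lambda\big(\min_ia_i(x)\big).
\end{equation}
Say that $i$ is \emph{near} $x$ if $a_i(x)\le R$. Two opposite normals cannot both be near $x$, since $R\le N/C$. Each layer $\{a_i=j/|q_i|\}$ contains $O(N^{d-1})$ points of $\sigma$. By \eqref{depth}, the points with no near index contribute $O(Q^CN^{d-1}\int_{R-1}^\infty\lambda)$ to $H_\sigma$.

A layer is a coset of a lattice of covolume $|q_i|$ with a fundamental domain of diameter $O(Q^C)$. Nonparallel normals make an angle whose sine is at least $Q^{-2}$. Thus, in one layer, a strip $|a_{i'}|\le2R+2$ coming from a nonparallel normal contains $O(Q^CRN^{d-2})$ lattice points of norm $O(N)$. By \eqref{depth}, the points with two or more near indices contribute $O(Q^CRN^{d-2}\Lambda_0)$.

It remains to consider the points whose only near index is $i$. In the layer $j\le R|q_i|$, they are the lattice points of a convex region. Outside the strips just described, this region agrees with the orthogonal projection of $NF_i$ onto the layer. Their number is therefore
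$$
N^{d-1}\frac{\operatorname{area}F_i}{|q_i|}+O(Q^CRN^{d-2}).
$$
For each such point $x$, properties (i) and (ii) give
$$
\ell_{\Pi_{q_i}}(x_j)\le\ell_\sigma(x)\le\ell_{\Pi_{q_i}\cap(x_j+B_R)}(x_j).
$$
Sum over $j$ and $i$ and use Lemma \ref{half}. The main term is $N^{d-1}E_P$, and the errors are as stated.

For fixed $Q$, $\Theta_Q(R)\to0$ by (iii) and dominated convergence, since its terms are at most $\lambda(j/|q|)$. The last assertion follows on letting $N$, $R$ and $Q$ tend to infinity, in this order.
\end{proof}

We shall also need a lattice point count. The function $\ch_\nu$ is concave, so the set where it is less than $t$ has area $O(t)$, uniformly in $\nu$. Hence, for $t>0$,
\begin{equation}\label{cov}
\vol\big(\Omega\setminus(\Omega+t\nu)\big)=\int_{\Omega_\nu}\min(t,\ch_\nu(y))\,dy=tb_\Omega(\nu)+O(t^2).
\end{equation}
Counting lattice points in the convex sets $N\Omega$ and $N\Omega\cap(N\Omega+k)$, we get, uniformly in $k\in\Z^d$,
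\begin{equation}\label{count}
\begin{aligned}
|\sn\setminus(\sn+k)|&=N^d\vol\big(\Omega\setminus(\Omega+k/N)\big)+O(N^{d-1})\\
&=N^{d-1}b_\Omega(k)+O(N^{d-1}+N^{d-2}|k|^2).
\end{aligned}
\end{equation}

\section{Proof of Theorem \ref{strong}}\label{s3}

\begin{proof}[Proof of (1) and (2)]
If $\psi\in H^{1/2}$, then
$$
\int_1^\infty\omega(1/a)^2da\le C\sum_k|\hp(k)|^2\int_1^\infty\min(1,|k|^2/a^2)\,da<\infty .
$$
If also $\varphi\in A_\infty$, Lemma \ref{ainf} and Proposition \ref{geo} give the limit in (2). In particular, it holds when $\psi$ is a trigonometric polynomial.

By Andr\'eief's identity, $\det T_\sigma e^\psi=\int\exp\big(\sum_i\psi(\xi_i)\big)\,d\mathbb P$, where
$$
d\mathbb P=\frac1{|\sigma|!}\big|\det(e^{ix\cdot\xi_i})_{x,i}\big|^2\prod_idm(\xi_i).
$$
This probability measure is invariant under a common translation of all $\xi_i$. Jensen's inequality therefore gives $H_\sigma(\psi*F)\le H_\sigma(\psi)$ for every Fej\'er kernel $F$. Thus $\liminf N^{1-d}H_{\sn}(\psi)\ge E_\Omega(\psi*F)$. Letting the order of $F$ grow proves (1). This also covers the case $E_\Omega=\infty$ of (2).
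\end{proof}

\begin{proof}[Proof of (3)]
We construct smooth functions $0=\psi_0\le\psi_1\le\cdots$ and cubes $Y_j=\{1,\dots,N_j\}^d$. Given $\psi_{j-1}$, put $K=\max e^{\psi_{j-1}}$. Choose an integer $k$ so large that $\delta=Kk^{-d}$ satisfies $K\delta\le2^{-j}$. Then choose an integer $n$ with $n\log2>jk^{d-1}$, and set $N_j=nk$.

Let $\mu$ be the uniform probability measure on the $n^d$ points of $\frac{2\pi}n\Z^d$ in $\T^d$. The matrix $T_{Y_j}\mu$ is a direct sum of $n^d$ matrices of order $k^d$ with all entries $1$. Since $T=T_{Y_j}e^{\psi_{j-1}}\le K$,
\begin{equation}\label{gain}
\det(T+\delta T_{Y_j}\mu)\ge\det T\cdot\det(I+K^{-1}\delta T_{Y_j}\mu)=2^{n^d}\det T .
\end{equation}

Fix a smooth bump $0\le\chi\le1$ on $\R^d$ equal to $1$ near $0$. For small $r$, put
$$
f_r=M_r\sum_{z\in\operatorname{supp}\mu}\chi\Big(\frac{\cdot-z}r\Big),
$$
with $M_r>0$ chosen so that $\int(e^{f_r}-1)\,dm=\delta$. As $r\to0$ we have $M_r=O(\log(1/r))$ and $e^{f_r}m\to m+\delta\mu$ weakly. Moreover $\|f_r\|_1\to0$ and, because $d\ge2$,
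$$
\|f_r\|_{H^{1/2}}^2=O(M_r^2r^{d-1})\to0 .
$$
Set $\psi_j=\psi_{j-1}+f_r$. By \eqref{gain}, together with $\psi_{j-1}\ge0$ and $H_{Y_j}(\psi_{j-1})\ge0$, a small enough $r$ gives
$$
H_{Y_j}(\psi_j)>jN_j^{d-1},\qquad\|f_r\|_{H^{1/2}}\le2^{-j},\qquad N_i^d\|f_r\|_1\le2^{-j}\quad(i<j).
$$

The limit $\psi$ of the $\psi_j$ lies in $H^{1/2}$. Also $e^\psi\in L^1$, since $\|e^{\psi_j}-e^{\psi_{j-1}}\|_1\le K\delta\le2^{-j}$. Determinants increase with the symbol, so $H_{Y_j}(\psi)\ge jN_j^{d-1}-1$. Finally, $\sigma_{CN_j}$ contains a translate of $Y_j$ for some $C=C(\Omega)$, and Lemma \ref{mono} applies.
\end{proof}

\section{Proofs of Theorem \ref{main} and Theorem \ref{three}}\label{s4}

Write $Z_\sigma=H_\sigma-V_\sigma$. In dimension one, a subscript $n$ refers to the set $\{1,\dots,n\}$. Since $\widehat{u_\zeta}(0)=0$ and $|\widehat{u_\zeta}(k)|=|\zeta|/|k|$ for $k\ne0$, we have $V_n(u_\zeta)=|\zeta|^2(\log n+1+\gamma)+O(1/n)$. Theorem \ref{pure} thus reads
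\begin{equation}\label{oned}
Z_n(u_\zeta)=\mathcal C(\zeta)+O(1/n).
\end{equation}

We first smooth the symbol. Fix smooth real functions $U_1,U_2$ on $\R$ which agree for $|y|\ge1$ with $\log|y|$ and $\mathbf 1_{\{y>0\}}$ respectively. Put $U_\zeta=2\alpha U_1+2\pi\kappa U_2$. For $0<s\le s_*$, with $s_*$ small and fixed, define $\psi^s$ by replacing \eqref{fhsym} with
$$
\psi^s(\xi)=2\alpha\log s+U_{\zeta(\xi)}\big(\rho(\xi)/s\big)+\psi_0(\xi).
$$
Then $\psi^s=\psi$ where $\dist(\xi,\Sigma)\ge s$. Also
\begin{equation}\label{size}
\begin{gathered}
\psi^s=2\alpha\log(|\rho|+s)+O(1)\quad\text{near }\Sigma,\\
|\partial^\beta\psi^s|\le C_\beta\big(\dist(\cdot,\Sigma)+s\big)^{-|\beta|}\quad(\beta\ne0).
\end{gathered}
\end{equation}
All estimates below are uniform when $\Sigma$ and $\alpha$ are fixed and the smooth data of $\psi$ range over bounded sets in $C^\infty$. In particular, they apply with $d=1$ to $u_\zeta$ and $u_\zeta^s$, uniformly for bounded $\kappa$.

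We claim that, uniformly in $s$,
\begin{equation}\label{unif}
[e^{\psi^s}]\le C,\qquad\|\psi^s(\cdot+v)-\psi^s\|_2^2\le C|v| .
\end{equation}
If the side $r$ of a cube $I$ is small compared with $\dist(I,\Sigma)+s$, then $\psi^s$ has bounded oscillation on $I$. On any other small cube, both $\langle e^{\psi^s}\rangle_I$ and $\exp\langle\psi^s\rangle_I$ are comparable to $r^{2\alpha}$, because $2\alpha>-1$. On large cubes both are comparable to $1$. For the second bound, the difference is $O(|v|/\dist(\xi,\Sigma))$ where $\dist(\xi,\Sigma)\ge2|v|$. On the remaining set, both terms differ from $2\alpha\log(|v|+s)$ by functions of squared $L^2$ norm $O(|v|)$.

By Lemma \ref{ainf} and \eqref{unif}, $\lambda(a)\le C/(1+a)$ for $\psi^s$, both for $\ell$ and for $\ell^V$. Summing over $\sn$ gives
\begin{equation}\label{crude}
0\le H_{\sn}(\psi^s),\,V_{\sn}(\psi^s)\le CN^{d-1}\log(2+N).
\end{equation}

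\begin{lem}\label{meso}
For each $\varepsilon\in(0,1)$ there is $\eta>0$ such that $Z_{\sn}(\psi^s)=O(N^{d-1-\eta})$ for $N^{-1+\varepsilon}\le s\le s_*$.
\end{lem}

\begin{proof}
Take $R=N^{1-\varepsilon/2}$ and $Q\le N$. Lemma \ref{local} applies with $L=1/s$, and the ratio of the maximum to the minimum of $e^{\psi^s}$ is at most $N^C$. Hence $\Theta_Q(R)$ and $\int_{R-1}^\infty\lambda$ are smaller than any power of $N$. Consequently $\Lambda_0=O(\log N)$. For $\ell^V$, this says that $\sum|k||\widehat{\psi^s}(k)|^2=O(\log N)$, so $E_\Omega(\psi^s)=O(\log N)$.

By Proposition \ref{geo}, both $N^{1-d}H_{\sn}(\psi^s)$ and $N^{1-d}V_{\sn}(\psi^s)$ equal
$$
E_\Omega(\psi^s)+O\big((Q^{-1}+Q^CN^{-\varepsilon/2})\log N\big).
$$
Take $Q$ to be a sufficiently small power of $N$.
\end{proof}

For smaller $s$ we differentiate in $s$. For a real continuous function $f$, put
\begin{align*}
K_\sigma[f](\xi)&=e^{f(\xi)}\max\Big\{|p(\xi)|^2:p\in\PP_\sigma,\ \int|p|^2e^f\,dm=1\Big\},\\
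D_\sigma[f](\xi)&=\int\big(f(\xi)-f(\xi+v)\big)\Big|\sum_{x\in\sigma}e^{ix\cdot v}\Big|^2dm(v),\\
J_\sigma[f]&=K_\sigma[f]-|\sigma|-D_\sigma[f].
\end{align*}
The operator $D_\sigma$ is the Fourier multiplier $|\sigma\setminus(\sigma+k)|$. Jacobi's formula for the derivative of a determinant gives
\begin{equation}\label{deriv}
\frac d{ds}Z_\sigma(\psi^s)=\int\partial_s\psi^s\cdot J_\sigma[\psi^s]\,dm .
\end{equation}
Here $\partial_s\psi^s=s^{-1}W_\zeta(\rho/s)$, where $W_\zeta(y)=2\alpha-yU_\zeta'(y)$ vanishes for $|y|\ge1$. In particular $\|\partial_s\psi^s\|_1\le C$.

Let $\tau=\max(0,-2\min\alpha)$, so that $0\le\tau<1$.

\begin{lem}\label{christ}
For large $N$, we have $K_{\sn}[\psi^s]\le CN^d\max(1,(Ns)^{-\tau})$ on $\{|\rho|\le s\}$. Moreover, for $s\le1/N$,
\begin{equation}\label{tiny}
|Z_{\sn}(\psi)-Z_{\sn}(\psi^s)|\le CN^{d-1}\big((Ns)^{1-\tau}+Ns\log(1/s)\big).
\end{equation}
\end{lem}

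\begin{proof}
Let $w=\exp(\psi^{s'}/2)$ with $s'=\max(s,1/N)$. By \eqref{size},
$$
w(\xi)\le C(1+N|\xi-\xi'|)^Cw(\xi').
$$
Every $p\in\PP_{\sn}$ is reproduced by convolution with a fixed Schwartz function dilated to the scale $1/N$. Hence $w|\nabla p|\le CN\|wp\|_\infty$. It follows that $w|p|\ge c\|wp\|_\infty$ on some ball of radius $c/N$.

On at least half of this ball the distance to $\Sigma$ is at least $c'/N$, and there $e^{\psi^s}\ge cw^2$. Thus $\|wp\|_\infty^2\le CN^d\int|p|^2e^{\psi^s}dm$. This gives $K_{\sn}[\psi^s]\le CN^de^{\psi^s}w^{-2}$, and the first claim follows from \eqref{size}.

Also $|D_{\sn}[\psi^s]|\le CN^d\log(1/s)$. As $s\to0$, we have $e^{\psi^s}\to\varphi$ in $L^1$ and $\psi^s\to\psi$ in $L^2$. Integrating \eqref{deriv} from $0$ proves \eqref{tiny}.
\end{proof}

The next lemma says that $K_{\sn}$ and $D_{\sn}$ are determined locally. Put $\mu=1-N^{-1/10}$ and $r=N^{-4/5}$.

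\begin{lem}\label{compare}
Let $f_1,f_2$ be real continuous functions on $\T^d$ bounded by $C\log N$, and let $\xi_1,\xi_2\in\T^d$. Suppose that, for $|v|\le r$ and $\mu_1,\mu_2\in\{\mu,1\}$,
$$
f_1(\xi_1+\mu_1v)-f_1(\xi_1)=f_2(\xi_2+\mu_2v)-f_2(\xi_2)+O(N^{-1/10}).
$$
Then
\begin{align*}
K_{\sn}[f_2](\xi_2)&=\big(1+O(N^{-1/10})\big)K_{\sn}[f_1](\xi_1),\\
D_{\sn}[f_2](\xi_2)&=D_{\sn}[f_1](\xi_1)+O(N^{d-1/10}).
\end{align*}
\end{lem}

\begin{proof}
We may assume $\xi_i=0$ and $f_i(0)=0$. Let $p$ be extremal for $K_{\sn}[f_1](0)$. Then $N^{-C}\le|p(0)|\le\|p\|_\infty\le N^C$. Let $g(v)=\int e^{iy\cdot v}\chi(y)\,dy$, where $\chi$ is a smooth probability density supported in $\Omega$. Define
$$
F(v)=p(\mu v)\,g\big((1-\mu)Nv\big),\qquad\widetilde p(v)=\sum_{k\in\Z^d}F(v+2\pi k).
$$
By convexity, the spectrum of $F$ lies in $\mu N\Omega+(1-\mu)N\Omega=N\Omega$. Hence $\widetilde p\in\PP_{\sn}$.

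Since $(1-\mu)Nr=N^{1/10}$ and $g$ is a Schwartz function,
$$
\widetilde p=F\mathbf 1_{\{|v|\le r\}}+O(N^{-M})\quad\text{on }[-\pi,\pi]^d
$$
for every $M$. As $|g|\le1=g(0)$, the hypothesis and the substitution $v\mapsto\mu v$ give
$$
\int|\widetilde p|^2e^{f_2}dm\le1+O(N^{-1/10}),\qquad\widetilde p(0)=p(0)\big(1+O(N^{-1})\big).
$$
This proves one inequality for $K$. The other follows by symmetry.

The kernel defining $D_{\sn}$ has total mass $|\sn|$. Its integral against $1-\cos(k\cdot v)$ is $|\sn\setminus(\sn+k)|\le CN^{d-1}|k|$. Averaging over the $k\in\Z^d$ with $\|k\|_\infty\le C/r$ shows that its mass outside $\{|v|\le r\}$ is $O(N^{d-1}/r)=O(N^{d-1/5})$. The claim for $D$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\varepsilon=1/40$, $s_0=N^{-1-\varepsilon}$ and $s_1=N^{-1+\varepsilon}$. By Lemma \ref{meso} and \eqref{tiny},
\begin{equation}\label{reduce}
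Z_{\sn}(\psi)=Z_{\sn}(\psi^{s_0})-Z_{\sn}(\psi^{s_1})+O(N^{d-1-\eta}).
\end{equation}

Fix $z\in\Sigma$, and write $\nu=\nu(z)$ and $\zeta=\zeta(z)$. Let $q=q(z)$ be a lattice point nearest to $N^{1/2}\nu$, chosen measurably, and put $\widehat q=q/|q|$. For $s_0\le s\le s_1$ and $|t|\le s$, we apply Lemma \ref{compare} to
$$
f_1=\psi^s,\quad\xi_1=z+t\nu,\qquad f_2(v)=u_\zeta^{|q|s}(q\cdot v),\quad\xi_2=t\widehat q .
$$
For $|v|\le r$ we have $\rho(\xi_1+v)=t+\nu\cdot v+O(r^2)$ and $|\widehat q-\nu|=O(N^{-1/2})$. Since $U_\zeta'$ is bounded,
$$
f_i(\xi_i+v)=\mathrm{const}_i+U_\zeta\Big(\frac{t+\nu\cdot v}s\Big)+O\Big(N^{1/2}r+\frac{r^2+N^{-1/2}r}s\Big)
$$
for $i=1,2$. The error is $O(N^{-1/4})$. Moreover $|U_\zeta'(y)|\le C/(1+|y|)$ and $|t|\le s$, so replacing $v$ by $\mu v$ changes the middle term by $O(1-\mu)$. The hypothesis of the lemma therefore holds.

The cosets of $\Z q$ split $\sn$ into arithmetic progressions, of lengths $n_1,\dots,n_I$ say, with $n_i\le CN^{1/2}$. Polynomials belonging to different cosets are orthogonal for the weight $e^{f_2}$. Also $|\sn\setminus(\sn+jq)|=\sum_i\min(|j|,n_i)$ for $j\in\Z$. Hence, exactly,
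$$
J_{\sn}[f_2](v)=\sum_iJ_{n_i}[u_\zeta^{|q|s}](q\cdot v).
$$
By Lemma \ref{christ}, $K_{\sn}[\psi^s]$ and $J_{\sn}[\psi^s]$ are $O(N^{d+\varepsilon})$ on $\{|\rho|\le s\}$. So Lemma \ref{compare} yields
$$
J_{\sn}[\psi^s](z+t\nu)=\sum_iJ_{n_i}[u_\zeta^{|q|s}](|q|t)+O(N^{d+\varepsilon-1/10}).
$$

Insert this in \eqref{deriv}, using the coordinates $(z,t)$. The Jacobian is $1+O(s)$, and $\zeta(z+t\nu)=\zeta(z)+O(s)$. In dimension one, \eqref{deriv} reads
$$
\frac d{ds}Z_n(u_\zeta^{|q|s})=\frac{|q|}{2\pi}\int\frac1sW_\zeta\Big(\frac ts\Big)J_n[u_\zeta^{|q|s}](|q|t)\,dt .
$$
Consequently
$$
\frac d{ds}Z_{\sn}(\psi^s)=\int_\Sigma\frac1{|q|}\sum_i\frac d{ds}Z_{n_i}(u_\zeta^{|q|s})\,d\varsigma+O(N^{d+\varepsilon-1/10}).
$$
Integrate over $[s_0,s_1]$. The error becomes $O(N^{d-1-1/20})$, and \eqref{reduce} gives
\begin{equation}\label{fibre}
Z_{\sn}(\psi)=\int_\Sigma\frac1{|q|}\sum_i\Big(Z_{n_i}(u_\zeta^{|q|s_0})-Z_{n_i}(u_\zeta^{|q|s_1})\Big)d\varsigma+O(N^{d-1-\eta}).
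\end{equation}

Let $n_0=\lfloor N^{(1-\varepsilon)/2}\rfloor$. If $n_i>n_0$, then $n_i|q|s_1\ge cN^{\varepsilon/2}$ and $n_i|q|s_0\le CN^{-\varepsilon}$. By Lemma \ref{meso} and \eqref{tiny} in dimension one, together with \eqref{oned}, the $i$th summand in \eqref{fibre} is $\mathcal C(\zeta)+O(N^{-\eta})$. If $n_i\le n_0$, the summand is $O(\log N)$ by \eqref{crude}.

Finally, \eqref{count} gives
$$
\frac I{|q|}=\frac{|\sn\setminus(\sn+q)|}{|q|}=N^{d-1}\big(b_\Omega(\nu)+O(N^{-1/2})\big).
$$
It also gives
\begin{align*}
n_0\,\#\{i:n_i\le n_0\}&\le\sum_i(2n_0-n_i)_+=2n_0I-|\sn\setminus(\sn+2n_0q)|\\
&=O(n_0N^{d-1}+N^{d-2}n_0^2|q|^2).
\end{align*}
Thus $\#\{i:n_i\le n_0\}/|q|=O(N^{d-1-\varepsilon/2})$, and the theorem follows from \eqref{fibre}.
\end{proof}

To expand $V_{\sn}$, put $\Delta(v)=\|\psi(\cdot+v)-\psi\|_2^2$ and $M(v)=2\pi\int_\Sigma|\zeta|^2|\nu\cdot v|\,d\varsigma$.

\begin{lem}\label{struct}
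As $v\to0$, $\Delta(v)=M(v)+O(|v|^{5/4})$.
\end{lem}

\begin{proof}
Let $\delta=|v|$ and $s=\delta^{3/2}$. Each change made below has squared $L^2$ norm $O(\delta^{3/2})$. First replace $\psi$ by $\psi^s$. Next discard the set $\dist(\xi,\Sigma)\ge\delta^{1/2}$, using \eqref{size}. At $\xi=z+t\nu$ with $|t|\le\delta^{1/2}$, we have $\rho(\xi+v)=t+\nu\cdot v+O(\delta^2)$, and so
$$
\psi^s(\xi+v)-\psi^s(\xi)=U_{\zeta(z)}\Big(\frac{t+\nu\cdot v}s\Big)-U_{\zeta(z)}\Big(\frac ts\Big)+O(\delta^{1/2}).
$$
Drop the last term. Then replace $2\alpha\log s+U_\zeta(t/s)$ by $U^0(t)=2\alpha\log|t|+2\pi\kappa\mathbf 1_{\{t>0\}}$, and let $t$ range over $\R$.

The Jacobian is $1+O(\delta^{1/2})$. The Hilbert transform of the indicator of an interval is orthogonal to that indicator and has the same norm, whence
$$
\int_\R|U^0(t+y)-U^0(t)|^2dt=4\pi^2|\zeta|^2|y| .
$$
Therefore $\Delta(v)^{1/2}=M(v)^{1/2}+O(\delta^{3/4})$.
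\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Let $\Lambda_N=N\sum_{k\ne0}|\hp(k)|^2\delta_{k/N}$. Let $\Lambda$ be the image of the measure $|\zeta|^2t^{-2}\,dt\,d\varsigma$ on $\R\times\Sigma$ under $(t,z)\mapsto t\nu(z)$. By Lemma \ref{struct},
$$
\int2(1-\cos y\cdot v)\,d\Lambda_N(y)=N\Delta(v/N)\to M(v)=\int2(1-\cos y\cdot v)\,d\Lambda(y).
$$
So the symmetric infinitely divisible laws with L\'evy measures $\Lambda_N$ converge to the one with L\'evy measure $\Lambda$. By \cite[Theorem 8.7]{Sa}, this implies $\int f\,d\Lambda_N\to\int f\,d\Lambda$ for bounded continuous $f$ vanishing near $0$. The bound $\Delta(v)\le C|v|$ gives $\int_{|y|\le\delta}|y|^2d\Lambda_N\le C\delta$. Hence the convergence extends to all bounded continuous $f$ with $f(y)=O(|y|^2)$.

We apply this to differences of the three functions
\begin{gather*}
f_0(y)=b_\Omega(y)e^{-|y|},\qquad f_1(y)=\vol\big(\Omega\setminus(\Omega+y)\big),\\
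f_2(y)=\frac1\pi\int_{\partial\Omega}\int_1^\infty\frac{1-\cos(t\,n\cdot y)}{t^2}\,dt\,dS .
\end{gather*}
Each is bounded, continuous and equal to $b_\Omega(y)+O(|y|^2)$. By Lemma \ref{struct},
$$
\frac12\int f_2\,d\Lambda_N=\frac1{4\pi}\int_{\partial\Omega}\int_{1/N}^\infty\Delta(tn)\frac{dt}{t^2}\,dS=A\log N+\mathrm{const}+o(1).
$$
Since $\int(f_0-f_2)\,d\Lambda_N$ converges, the limit $E^{\rm ren}_\Omega(\psi)$ exists.

By \eqref{count}, the quantity $N^{1-d}|\sn\setminus(\sn+k)|-Nf_1(k/N)$ is bounded uniformly in $k$ and $N$. It tends to $0$ for each fixed $k$, by Proposition \ref{geo} for $V$ applied to $\cos(k\cdot\xi)$. Dominated convergence gives
$$
N^{1-d}V_{\sn}(\psi)=\frac12\int f_1\,d\Lambda_N+o(1).
$$
Now use the convergence of $\int(f_1-f_0)\,d\Lambda_N$, formula \eqref{cov}, and the identity $\int_0^\infty(\min(t,c)-te^{-t})\,t^{-2}dt=\log c+1+\gamma$. We obtain
\begin{multline}\label{Vexp}
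N^{1-d}V_{\sn}(\psi)=A\log N+E_\Omega^{\rm ren}(\psi)\\
+\int_\Sigma|\zeta|^2\int_{\Omega_\nu}\big(\log\ch_\nu(y)+1+\gamma\big)\,dy\,d\varsigma+o(1).
\end{multline}
Combine this with Theorem \ref{main}. The terms containing $1+\gamma$ cancel.
\end{proof}

\section{Entanglement entropy of free fermions}\label{s5}

The entropy is an average of logarithms of determinants with positive symbols, through a representation of the kind used in \cite{CH}. For $0\le x\le1$ and $|\operatorname{Im}t|<\pi$, put
$$
F(x,t)=\frac{\log(1-x+xe^t)-xt}{4\sinh^2(t/2)} .
$$
This function is holomorphic in $t$. It vanishes at $x=0$ and $x=1$, and
$$
\partial_x^2F=-\frac{e^t}{(1-x+xe^t)^2}.
$$
Integrating over real $t$ gives $-1/(x(1-x))=h''(x)$, so $h(x)=\int_\R F(x,t)\,dt$. Therefore
\begin{equation}\label{rep}
S_N=\int_\R\frac{H_{\sn}(t\mathbf 1_{\mathcal F})}{4\sinh^2(t/2)}\,dt .
\end{equation}
The symbol $\exp(t\mathbf 1_{\mathcal F})$ is a Fisher--Hartwig symbol with $\zeta=it/2\pi$, if $\nu$ points into $\mathcal F$. To integrate Theorem \ref{main} in $t$, we must control large $t$. The power saving in that theorem makes this possible.

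\begin{proof}[Proof of Theorem \ref{entropy}]
Set
$$
I_N(t)=\frac{N^{1-d}Z_{\sn}(t\mathbf 1_{\mathcal F})-a\,\mathcal C(it/2\pi)}{4\sinh^2(t/2)} .
$$
We show that $\int_\R I_N\,dt\to0$.

Write $|G(1+it/2\pi)|^2$ as $G(1+it/2\pi)G(1-it/2\pi)$. Then $I_N$ extends holomorphically to the strip $|\operatorname{Im}t|\le\frac9{10}\pi$. In this strip $|1-x+xe^t|\ge c(1-x+xe^{\operatorname{Re}t})$, so $\int_0^1|\partial_x^2F|\,dx\le C$. Hence $|F(x,t)|\le Cx(1-x)$. For $T=T_{\sn}\mathbf 1_{\mathcal F}$ we have
$$
\operatorname{Tr}(T-T^2)=2V_{\sn}(\mathbf 1_{\mathcal F})=O(N^{d-1}\log N).
$$
The function $\mathcal C(it/2\pi)$ vanishes to second order at $0$ and grows at most polynomially in the strip. It follows that $|I_N|\le C\log N$ there.

Theorem \ref{main} holds uniformly for $t\in[1,2]$, so $|I_N|\le CN^{-\eta}$ on this segment. The harmonic measure of the segment in the slit strip, seen from a real point $t$, is at least $ce^{-5|t|/9}$. By the two-constants theorem,
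\begin{equation}\label{mid}
|I_N(t)|\le C(\log N)\exp\big(-c(\log N)^{1/6}\big)\qquad\text{for real }|t|\le\tfrac32\log\log N .
\end{equation}

For real $|t|\ge1$, apply \eqref{BL} to $\psi=t\mathbf 1_{\mathcal F}$. By \eqref{ker}, its integrand is at most
$$
\min\Big(|t|,\ Ce^{|t|}\big(R\dist(\xi,\Sigma)\big)^{-20}\Big).
$$
Thus $\lambda(2R)\le Ce^{|t|/10}/R$ for $R\ge1$. Also $\lambda(0)\le|t|$, so $H_{\sn}(t\mathbf 1_{\mathcal F})\le Ce^{|t|/10}N^{d-1}\log N$. Consequently $|I_N(t)|\le Ce^{-9|t|/10}\log N$. The integral of this bound over $|t|\ge\frac32\log\log N$ tends to $0$. Together with \eqref{mid}, this proves $\int_\R I_N\,dt\to0$.

Since $\int_\R t^2/(4\sinh^2(t/2))\,dt=2\pi^2/3$, formula \eqref{rep} now gives
$$
S_N=\frac{2\pi^2}3V_{\sn}(\mathbf 1_{\mathcal F})+a\Big(\Upsilon-\frac{1+\gamma}6\Big)N^{d-1}+o(N^{d-1}).
$$
Inserting \eqref{Vexp} with $|\zeta|^2=1/4\pi^2$ completes the proof.
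\end{proof}

\end{document}
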